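\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\E{\mathrm{e}}
\def\iu{\mathrm{i}}
\def\dd{\mathrm{d}}
\def\di{\,\mathrm{d}}
\def\p{\partial}
\def\pb{\overline{\partial}}
\def\om{\omega}
\def\Om{\Omega}
\def\a{\alpha}
\def\e{\varepsilon}
\def\Hf{\mathfrak{H}}
\def\G{\mathcal{G}}
\def\I{\mathcal{I}}
\def\Prj{\mathcal{P}}
\def\Odr{\mathcal{O}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\allowdisplaybreaks

\title{\textbf{On the spectrum of two-dimensional periodic domains with holes and handles}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider periodic Schr\"odinger operators on a connected surface with a free cocompact action of $\mathbb{Z}^K$. The surface may have a boundary carrying Dirichlet, Neumann, Robin or mixed conditions. We prove that the spectrum is purely absolutely continuous, with no assumption on the topology of the cell and no symmetry. In particular, there are no flat bands in a periodically perforated plane or in a planar waveguide with periodic obstacles. We also show that the Landau Hamiltonian with rational flux has no eigenvalues in the exterior of a doubly periodic array of obstacles.
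\end{abstract}

\section*{Introduction}

The spectrum of a periodic elliptic operator consists of bands. A basic question is whether a band can shrink to a point and so produce an eigenvalue of infinite multiplicity. For the Schr\"odinger operator in the whole space this was excluded by L.~Thomas \cite{Th}, who continued the quasimomentum into the complex plane. The same answer is expected for the Laplacian in a periodic domain. This is a long-standing problem of the theory of waveguides and photonic crystals; we refer to the survey \cite{Ku}.

Most is known in dimension two. Operators on the whole plane with a magnetic potential and a metric were treated in \cite{BS}, \cite{Mo}, \cite{KL}. Simply connected periodic waveguides were treated in \cite{SW}, \cite{SSh}, \cite{ShS}, the last paper allowing measurable metrics and non-smooth boundaries. In all these cases the cell is a torus or a cylinder, and after a change of variables the free operator is diagonalized by a Fourier series. This is no longer possible once the cell has a hole or a handle. The method of L.~Friedlander \cite{Fr1}, \cite{Fr2} needs no diagonalization, but it requires a mirror symmetry. As far as we know, the question has remained open even for the Dirichlet Laplacian in a strip or a plane with one smooth non-symmetric obstacle per period. The same is true for the Laplace--Beltrami operator on an abelian covering of a closed surface of higher genus. Topology does matter in related models: periodic graphs with cycles can have flat bands \cite{Ku}, and so can abelian coverings of manifolds of higher dimension \cite{KOS}.

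In the present paper we answer the question for two-dimensional cells of arbitrary topology. The idea is taken from the work of D.~Borisov \cite{Bo} on eigenvalues emerging from the threshold for two layers coupled by a window. He reduces that problem to a scalar equation whose leading term is a weighted integral of $l_\Psi^2$, where $l_\Psi$ is the coefficient of the square root singularity of a limiting solution $\Psi$ at the edge of the window. This coefficient cannot vanish identically, because the derivative of $\Psi$ along the layers would then be a solution of an excluded kind.

A holomorphic differential turns any periodic surface into a system of straight strips coupled by windows, the edges being the zeros of the differential. For suitable large complex quasimomenta we reduce the eigenvalue equation to a finite linear system. Its limit is the Gram matrix of the edge coefficients, and an analogue of Borisov's argument shows that this matrix is non-degenerate.

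Several other tools are borrowed as well. The complex quasimomentum is due to \cite{Th}, the factorization through Cauchy--Riemann operators to \cite{BS}, and the use of isothermal coordinates and reflections to \cite{KL}, \cite{ShS}. Holomorphic phases with critical points were introduced for inverse problems by A.~Bukhgeim \cite{Bu} and were used on Riemann surfaces in \cite{GT}.

\section{Setting of the problem and the main results}

Let $\Pi$ be a connected Lipschitz surface, that is, a two-dimensional manifold whose charts take values in a closed half-plane and have locally bi-Lipschitz transition maps. It may have a boundary and need not be orientable. Let the group $\Gamma=\mathbb{Z}^K$, $K\geqslant1$, act on $\Pi$ freely and properly discontinuously by locally bi-Lipschitz maps. We suppose that the cell $M:=\Pi/\Gamma$ is compact. Function spaces on $M$ are defined by a finite atlas, and those on $\Pi$ by its lift.

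The following objects are given on $M$. We keep the same symbols for their periodic lifts to $\Pi$.
\begin{enumerate}
\item[(A1)] A measurable Riemannian metric $g$, bounded and uniformly positive in the charts. Its area element is $\dd S$.
\item[(A2)] A real $1$-form $A$ such that $A\in L_{2p}(M)$ and $\dd A\in L_p(M)$ for some $p>1$. Here $\dd A$ is taken in the sense of distributions in the interior of $M$.
\item[(A3)] A real Borel measure $\nu$ such that $|\nu|(B_\rho)\leqslant c\rho^\delta$ for some $\delta>0$ and all coordinate discs $B_\rho$ of radius $\rho$. It may charge $\p M$.
\item[(A4)] A set $\Sigma\subseteq\p M$, possibly empty, which is a finite union of closed arcs and components of $\p M$.
\end{enumerate}
Under (A3) the restriction of continuous functions extends to a compact operator from $W_2^1(M)$ into $L_2(|\nu|)$, see \cite{Ma}. Multiplication by $A$ is compact from $W_2^1(M)$ into $L_2(M)$. Hence the form
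\begin{equation}\label{1.1}
\mathfrak{h}[u]:=\int\limits_\Pi|\dd u+\iu Au|_g^2\di S+\int\limits_\Pi|u|^2\di\nu,
\qquad u\in W_2^1(\Pi),\quad u|_\Sigma=0,
\end{equation}
is closed and lower semibounded in $L_2(\Pi,\dd S)$. We denote the associated self-adjoint operator by $\mathcal{H}$.

\begin{theorem}\label{th1.1}
Under the assumptions {\rm(A1)--(A4)} the spectrum of $\mathcal{H}$ is purely absolutely continuous.
\end{theorem}

The theorem applies, for instance, to the Laplace--Beltrami operator on every connected infinite abelian covering of a closed surface, since one can pass to a torsion-free subgroup of finite index. We state the planar case separately.

\begin{theorem}\label{th1.2}
Let $\Om\subseteq\mathbb{R}^2$ be a connected Lipschitz domain, invariant under a lattice $\Gamma$ of rank one or two, with $\overline{\Om}/\Gamma$ compact. Let $V\in L_{p,loc}(\overline{\Om})$ and $\sigma\in L_{p,loc}(\p\Om)$, $p>1$, be real and periodic, and let $A$, $\Sigma$ be periodic and satisfy {\rm(A2), (A4)}. Then the operator associated with the form
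\begin{equation}\label{1.2}
\int\limits_\Om\big(|\nabla u+\iu Au|^2+V|u|^2\big)\di x+\int\limits_{\p\Om}\sigma|u|^2\di s,\qquad u|_\Sigma=0,
\end{equation}
has purely absolutely continuous spectrum. In particular, this holds for the Dirichlet and the Neumann Laplacian in $\Om$.
\end{theorem}

The next result concerns a vector potential which is not periodic.

\begin{theorem}\label{th1.3}
Let $\Om$, $V$, $\sigma$, $\Sigma$ be as in Theorem~\ref{th1.2}, with $\Gamma$ of rank two and $\Om\neq\mathbb{R}^2$. Let $A=\mathsf{b}x_1\dd x_2$, where $\mathsf{b}$ is a constant and $\mathsf{b}\cdot\mathrm{area}(\mathbb{R}^2/\Gamma)\in2\pi\mathbb{Q}$. Then the operator associated with (\ref{1.2}) has purely absolutely continuous spectrum.
\end{theorem}

All three theorems are deduced from a statement on the equation
\begin{equation}\label{1.3}
\int\limits_X\big\langle\dd u+\iu(A+z\theta)u,\ \dd v+\iu(A+\overline{z}\theta)v\big\rangle\di S+\int\limits_Xu\overline{v}\di\nu=0,
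\qquad v\in W_2^1(X),
\end{equation}
on a closed surface $X$. Here $z\in\mathbb{C}$, and inner products are antilinear in the second argument. The first integral depends only on the conformal class of the metric.

\begin{theorem}\label{th1.4}
Let $X$ be a closed connected Riemann surface, $\om\neq0$ a holomorphic $1$-form, and $\theta=\RE\om$. Let $A\in W_p^1(X)$, $p>1$, be a real $1$-form, and let $\nu$ satisfy {\rm(A3)}. Then there exist $t\in\mathbb{R}$ and a sequence $\tau_n\to+\infty$ such that for $z=t-\iu\tau_n$ the equation (\ref{1.3}) has no non-trivial solution $u\in W_2^1(X)$.
\end{theorem}

Theorem~\ref{th1.1} also covers planar domains slit along a periodic locally finite family of disjoint segments. The two banks of a slit are regarded as different parts of the boundary, and a chart at a tip is obtained by halving the polar angle. An operator $-\operatorname{div}G\nabla$ in $\Om$ with a positive periodic matrix $G\in C^2(\overline{\Om})$ is reduced to (\ref{1.1}) with $g=G^{-1}$ by the substitution $u\mapsto(\det G)^{1/4}u$. On the plane and in simply connected waveguides the condition on $\dd A$ is known to be unnecessary \cite{BS}, \cite{ShS}; we do not remove it here.

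The Landau levels show that the obstacles cannot be omitted in Theorem~\ref{th1.3}. They also show that Theorem~\ref{th1.1} fails in dimension three, cf.\ \cite{KOS}. Indeed, the metric $\dd x_1^2+\dd x_2^2+(\dd x_3-x_1\dd x_2)^2$ on $\mathbb{R}^2\times(\mathbb{R}/2\pi\mathbb{Z})$ is invariant under the action $x\mapsto(x_1+j,\,x_2+2\pi k,\,x_3+jx_2)$ of $\mathbb{Z}^2$. On the functions $f(x_1,x_2)\E^{\iu x_3}$ its Laplacian is the Landau Hamiltonian plus one.

\section{Reduction to a closed Riemann surface}

In this section we derive Theorems~\ref{th1.1}--\ref{th1.3} from Theorem~\ref{th1.4}.

Take a compactly supported Lipschitz function $\xi$ on $\Pi$ with $\sum_{\gamma\in\Gamma}\xi(\gamma^{-1}x)=1$, and put $h(x):=\sum_\gamma\gamma\,\xi(\gamma^{-1}x)\in\mathbb{R}^K$. Then $h(\gamma x)=h(x)+\gamma$, so $\theta_j:=\dd h_j$ are bounded closed forms on $M$. Since $\Pi$ is connected, $\theta_1$ has period one on some loop in the interior of $M$.

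\begin{lemma}\label{lm2.1}
Consider (\ref{1.3}) on $M$, with $\theta=\theta_1$ and with $u$, $v$ vanishing on $\Sigma$. Under {\rm(A1)--(A4)} there is $z\in\mathbb{C}$ for which it has only the trivial solution.
\end{lemma}

\begin{proof}
We perform three transformations. They change the surface and the coefficients independently of $z$, and take non-trivial solutions to non-trivial ones.

First we remove the boundary. Let $\Sigma'$ be the closure of $\p M\setminus\Sigma$. In $M\times\{\pm1\}^2$ we identify $(x,e_1,e_2)$ with $(x,-e_1,e_2)$ for $x\in\Sigma$, and with $(x,e_1,-e_2)$ for $x\in\Sigma'$. At a point of $\Sigma\cap\Sigma'$ four half-discs meet, and we map each of them onto a quadrant by halving the polar angle. The result is a closed Lipschitz surface $X_0$, possibly disconnected. We put $g$, $A$, $\theta$ on each copy of $M$, and take the sum of the four copies of $\nu$.

The form $\dd A$ acquires no singular part on the seams. Indeed, let $\varphi$ be a test function in a chart across a seam. Then $\int A\wedge\dd\varphi$ equals the integral over one copy of $M$ with $\varphi$ replaced by the alternating sum of its reflections. This sum is Lipschitz and vanishes on $\p M$, so integration by parts gives no boundary term.

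If $u$ is a solution on $M$, then $e_1u(x)$ belongs to $W_2^1(X_0)$ and solves (\ref{1.3}) on $X_0$. To see this, we note that testing it with $v$ amounts to testing $u$ with $\sum_{e_1,e_2}e_1v(\cdot,e_1,e_2)$, and this function vanishes on $\Sigma$. We lift everything to a component $X$ of the orientation covering of $X_0$. It projects onto $M$, so the solution remains non-trivial. The loop mentioned above, traversed twice, lifts to $X$, so $\theta$ still has a non-zero period.

Next we introduce a complex structure. We use the following facts from \cite{AIM}. A metric satisfying (A1) has local isothermal coordinates, and they are quasiconformal. Quasiconformal maps and their inverses are locally H\"older continuous, preserve $W_{2,loc}^1$, obey the chain rule and the change of variables formula, and have Jacobians in $L_{1+\e,loc}$ for some $\e>0$. The transition maps between positively oriented isothermal coordinates are holomorphic. Thus $X$ becomes a Riemann surface, and (\ref{1.3}) keeps its form.

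Condition (A3) persists with a smaller $\delta$ by H\"older continuity. If $f\in L_p$ and $\Phi$ is a quasiconformal map with Jacobian $J$, then locally, for $1<p_1<p$,
\begin{equation*}
\int|(f\circ\Phi)J|^{p_1}\leqslant\Big(\int|f|^p\Big)^{\frac{p_1}{p}}\Big(\int J^{\frac{p_1(p-1)}{p-p_1}}\Big)^{1-\frac{p_1}{p}},
\end{equation*}
and this is finite for $p_1$ close to one. We apply it to the densities $|A|^2\dd S$, $|\theta|^2\dd S$ and $\dd A$. The identity $\int A\wedge\dd\varphi=\int\varphi\di A$ for continuous $\varphi\in W_2^1$ is invariant, and so is the identity $\int\theta\wedge\dd\varphi=0$. Hence in the new coordinates $A,\theta\in L_{2p}$, $\dd A\in L_p$ and $\dd\theta=0$, with a smaller $p>1$.

Finally, the Hodge decomposition gives $\theta=\RE\om+\dd f_1$ and $A=A'+\dd f_2$. Here $\om$ is holomorphic, $A'\in W_p^1$, and $f_1,f_2\in W_{2p}^1$ are real. We have $\om\neq0$, since $\theta$ has a non-zero period. Multiplication of $u$ by $\E^{\iu(f_2+zf_1)}$ and of $v$ by $\E^{\iu(f_2+\overline{z}f_1)}$ preserves $W_2^1(X)$ and replaces $A$, $\theta$ by $A'$, $\RE\om$. It remains to apply Theorem~\ref{th1.4}.
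\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1.1}]
The Gelfand transform $u\mapsto\sum_\gamma\E^{-\iu k\cdot h(\gamma x)}u(\gamma x)$ represents $\mathcal{H}$ as the direct integral over $k\in[0,2\pi)^K$ of operators $\mathcal{H}(k)$ in $L_2(M)$. They are given by the form (\ref{1.1}) on $M$ with $A+\sum k_j\theta_j$ in place of $A$.

Fix $k_2,\ldots,k_K$. With respect to $k_1$ we have an entire self-adjoint family of type (B) with compact resolvent. By \cite[Ch.~VII]{K} its eigenvalues for real $k_1$ can be enumerated as real analytic functions. If one of them is a constant $\lambda$, then by the analytic Fredholm theorem $\lambda$ is an eigenvalue for all $k_1\in\mathbb{C}$. This contradicts Lemma~\ref{lm2.1}, applied to $A+\sum_{j\geqslant2}k_j\theta_j$ and $\nu-\lambda\,\dd S$.

Thus all these functions are non-constant, and the preimage of a Borel null set $\mathcal{N}\subset\mathbb{R}$ under each of them is a null set. By Fubini's theorem the spectrum of $\mathcal{H}(k)$ misses $\mathcal{N}$ for almost all $k$. Hence the spectral projector of $\mathcal{H}$ on $\mathcal{N}$ vanishes.
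\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1.2}]
We take $\Pi=\overline{\Om}$ and $\dd\nu=V\dd x+\sigma\,\dd s$. Condition (A3) holds with $\delta=1-1/p$ by H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1.3}]
Passing to a sublattice, we may assume that the flux through a cell is $2\pi j$, $j\in\mathbb{Z}$. Choose a small closed disc outside $\overline{\Om}$ and a smooth function supported in it with integral $2\pi j$. Let $\mathsf{b}_0$ be the sum of the translates of this function. Since $\mathsf{b}-\mathsf{b}_0$ has zero mean, it is the field of a smooth periodic potential $A'$.

Outside the translates of the disc the form $A-A'$ is closed, and by Stokes' theorem its periods lie in $2\pi\mathbb{Z}$. Therefore $\exp\big(\iu\int(A-A')\big)$ is single-valued on $\overline{\Om}$. Multiplication by this function transforms our operator into the one with the potential $A'$, to which Theorem~\ref{th1.2} applies.
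\end{proof}

\section{Cauchy--Riemann operators and edge coefficients}

From now on we work under the hypotheses of Theorem~\ref{th1.4}, with a fixed smooth conformal metric on $X$. We may assume that $p<2$. We denote
\begin{equation*}
\vartheta:=\IM\om,\qquad\mu:=-\tfrac14(\nu+\dd A),\qquad\|\cdot\|_\mu:=\|\cdot\|_{L_2(|\mu|)}.
\end{equation*}
The measure $\mu$ satisfies (A3); in particular, it has no atoms. For a measure $\mathsf{m}$ we put
\begin{equation*}
\I\mathsf{m}(x):=\int\limits_X\frac{\dd|\mathsf{m}|(y)}{\dist(x,y)},
\end{equation*}
and for a function or a form $f$ we write $\I f:=\I(|f|\dd S)$.

\begin{lemma}\label{lm3.1}
If $q>2$ is close enough to $2$, then $\|\I(b\mu)\|_{L_q}\leqslant c\|b\|_\mu$ for all $b\in L_2(|\mu|)$.
\end{lemma}

\begin{proof}
Let $\|b\|_\mu=1$, and let $F_\rho(x)$ be the integral of $|b|\di|\mu|$ over the disc of radius $\rho$ centered at $x$. Then $F_\rho\leqslant c\rho^{\delta/2}$ and $\|F_\rho\|_{L_1}\leqslant c\rho^2$. Hence $\|F_\rho\|_{L_q}\leqslant c\rho^{(2+(q-1)\delta/2)/q}$. The exponent exceeds one for $q$ close to $2$, and $\I(b\mu)\leqslant c+c\sum_{j\geqslant0}2^jF_{2^{-j}}$.
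\end{proof}

We fix such a $q$ with $2<q<2p/(2-p)$. Then $W_p^1\subset L_q$ and $W_p^2\subset W_q^1$, and the last two spaces are algebras of continuous functions.

For $(1,0)$-forms we use the inner product $(\a,\beta):=\frac{\iu}{2}\int_X\a\wedge\overline{\beta}$. Given a real $1$-form $C\in W_p^1$, we let
\begin{equation*}
D_Cb:=(\dd b+\iu Cb)^{1,0}.
\end{equation*}
This is a compact perturbation of $\p$, and hence a Fredholm operator from $W_2^1$ into $L_2$. By $\Hf(C)$ we denote the orthogonal complement of its range.

In a coordinate disc we can choose $\phi\in W_p^2$ with $\pb\phi=-\iu C^{0,1}$. Then $D_Cb=\E^{-\overline{\phi}}\p(\E^{\overline{\phi}}b)$. By Weyl's lemma, $\Hf(C)$ consists of the forms which are locally products of $\E^\phi$ and a holomorphic form. In particular, the orders of their zeros are well-defined.

Let $Z$ be the set of zeros of $\om$. Near each $P\in Z$ we fix a holomorphic coordinate $w$, $|w|<1$, in a small disc centered at $P$, such that
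\begin{equation*}
\om=\dd(w^m),\qquad m=m_P\geqslant2.
\end{equation*}
For $s\in(0,1]$ we put $\kappa_P(s):=\lceil sm_P\rceil-1$. Let $\Hf^s(C)$ be the space of those $\a\in\Hf(C)$ which vanish at each $P\in Z$ to order at least $\kappa_P(s)$. These spaces decrease with $s$ and coincide with $\Hf(C)$ for small $s$. Only finitely many collections $(\kappa_P(s))_{P\in Z}$ occur.

For $\a\in\Hf^s(C)$ we write, near $P$,
\begin{equation}\label{3.1}
\a=w^{\kappa_P(s)}f\di w,\qquad
l_P^s(\a):=\begin{cases}f(0),& sm_P\in\mathbb{Z},\\ 0,& sm_P\notin\mathbb{Z},\end{cases}
\end{equation}
and call $l_P^s(\a)$ the edge coefficients. If all of them vanish and $s<1$, then $\a\in\Hf^{s'}(C)$ for some $s'>s$.

To explain the name, let $m=2$ and $s=1/2$. In the flat coordinate $x_1+\iu x_2=w^2$ a half of the $w$-disc is a neighbourhood of the tip of a slit. A function with differential $l\di w$ equals $l\sqrt{x_1+\iu x_2}$ up to a constant. Division of a form by $\om$ corresponds to differentiation in $x_1$. Thus the second statement of the next lemma is the counterpart of the relation $l_\Psi\not\equiv0$ in \cite[Th.~1.6]{Bo}.

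We call $C$ non-resonant if its harmonic part has a period outside $2\pi\mathbb{Z}$.

\begin{lemma}\label{lm3.2}
If $C$ is non-resonant, then $\ker D_C=\{0\}$ and $\Hf^1(C)=\{0\}$.
\end{lemma}

\begin{proof}
Suppose that a function $b\not\equiv0$ satisfies $(\dd b+\iu Cb)^{0,1}=0$. Locally it is a product of $\E^\phi$ and a holomorphic function, so its zeros are isolated and have positive indices. The indices of the zeros of a function on a closed oriented surface sum to zero. Hence $b$ has no zeros.

The form $\dd\ln|b|+\iu(\dd\arg b+C)$ is of type $(1,0)$, which means that $C=*\dd\ln|b|-\dd\arg b$. The first term has no harmonic part. The second is closed and has periods in $2\pi\mathbb{Z}$. This contradicts the hypothesis, so there is no such $b$.

If $\a\in\Hf^1(C)$, then $\a/\om$ has no poles and solves the equation just considered. Thus $\a=0$. If $D_Cb=0$, then $\overline{b}$ solves the same equation with the non-resonant form $-C$. Thus $b=0$.
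\end{proof}

We now choose the quasimomenta.

\begin{lemma}\label{lm3.3}
There exist $t\in\mathbb{R}$, numbers $\tau_n\to+\infty$, real harmonic forms $\eta_n\to0$ and smooth functions $E_n$ with $|E_n|=1$ such that $C:=A+t\theta$ is non-resonant and
\begin{equation}\label{3.2}
\dd E_n=\iu(\tau_n\vartheta-\eta_n)E_n,\qquad E_n(P)\to1,\quad P\in Z.
\end{equation}
Moreover, there are numbers $s_1,\ldots,s_N\in(0,1)$, $N\geqslant0$, a basis $\a_j\in\Hf^{s_j}(C)$ of $\Hf(C)$, and bases $\a_{j,n}^\pm\in\Hf^{s_j}(C\pm\eta_n)$ of $\Hf(C\pm\eta_n)$, with the following properties.
\begin{enumerate}
\item[\rm(a)] For each $s$ the vectors $(l_P^s(\a_j))_{P\in Z}$ with $s_j=s$ are linearly independent.
\item[\rm(b)] The forms $\a_{j,n}^\pm$ are bounded in $W_p^2$ and converge uniformly to $\a_j$. The same is true for their coefficients $f$ in (\ref{3.1}), taken with $s=s_j$.
\end{enumerate}
\end{lemma}

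\begin{proof}
For real $t$, $\tau$ the space $\Hf^s(A+t\theta+\tau\vartheta)$ is the kernel of the operator
\begin{equation}\label{3.3}
\pb+\iu A^{0,1}+\tfrac12\zeta\,\overline{\om},\qquad\zeta:=\iu t-\tau,
\end{equation}
on the sections of the canonical bundle twisted by the divisor $-\sum\kappa_P(s)P$. It is a Fredholm operator from $W_q^1$ into $L_q$, and it is holomorphic in $\zeta\in\mathbb{C}$. The dimension of the kernel of such a family takes its minimal value outside a discrete set of $\zeta$, see \cite[Ch.~IV, Sec.~5]{K}. The form $A+t\theta$ is non-resonant outside a discrete set of $t$, because $\theta$ has a non-zero period. We fix $t$ so that $C$ is non-resonant and all these finitely many dimensions are minimal at $\zeta=\iu t$.

Fix a point $x_0$, a basis of $H_1(X,\mathbb{Z})$, and paths from $x_0$ to the points of $Z$. By Dirichlet's theorem on simultaneous approximation there are $\tau_n\to+\infty$ such that the integrals of $\tau_n\vartheta$ over all these cycles and paths tend to zero modulo $2\pi$. Let $\eta_n$ be the real harmonic form whose periods on the basis cycles are the corresponding small remainders. Then $\eta_n\to0$ with all derivatives. The function $E_n(x):=\exp\big(\iu\int_{x_0}^x(\tau_n\vartheta-\eta_n)\big)$ is single-valued and satisfies (\ref{3.2}). It follows that
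\begin{equation}\label{3.4}
D_{C\pm\tau_n\vartheta}=E_n^{\mp1}D_{C\pm\eta_n}E_n^{\pm1}.
\end{equation}
Hence $\Hf^s(C\pm\eta_n)=E_n^{\pm1}\Hf^s(C\pm\tau_n\vartheta)$, and by the choice of $t$
\begin{equation}\label{3.5}
\dim\Hf^s(C\pm\eta_n)\geqslant\dim\Hf^s(C).
\end{equation}

Let $T$ be the operator (\ref{3.3}) with $\zeta=\iu t$, and fix a closed complement of $\ker T$. We write an element of $\ker(T\pm\iu\eta_n^{0,1})$ as $y_0+y_1$, with $y_0\in\ker T$ and $y_1$ in the complement. Then $\|y_1\|\leqslant c\|Ty_1\|=o(1)\|y_0+y_1\|$. Thus for large $n$ the map $y_0+y_1\mapsto y_0$ is injective, and by (\ref{3.5}) it is bijective. So we have equality in (\ref{3.5}), and each element of $\Hf^s(C)$ is a limit of elements of $\Hf^s(C\pm\eta_n)$ in the $W_q^1$-norm of the twisted bundle. By elliptic regularity these elements are bounded in $W_p^2$.

We choose a basis $\a_j$ of $\Hf(C)$ containing a basis of each $\Hf^s(C)$, and let $s_j$ be the largest $s$ with $\a_j\in\Hf^s(C)$. Lemma~\ref{lm3.2} gives $s_j<1$. No non-trivial combination of the $\a_j$ with $s_j=s$ lies in $\Hf^{s'}(C)$ for $s'>s$, and this proves (a). Approximating each $\a_j$ as above and discarding finitely many $n$, we obtain bases satisfying (b).
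\end{proof}

In what follows we omit the index $n$. All limits are taken as $n\to\infty$, and $c$ stands for constants independent of large $n$. We write $D_\pm:=D_{C\pm\eta}$, and let $\Prj_\pm$ be the orthogonal projector onto $\Hf(C\pm\eta)$. For large $n$ the forms $C\pm\eta$ are non-resonant. Hence the identity
\begin{equation*}
D_\pm\G_\pm f=f-\Prj_\pm f
\end{equation*}
defines an operator $\G_\pm:L_2\to W_2^1$, and $\G_\pm D_\pm b=b$.

\begin{lemma}\label{lm3.4}
For each $(1,0)$-form $f\in L_q$ we have
\begin{equation*}
\|\G_\pm f\|_{W_q^1}\leqslant c\|f\|_{L_q},\qquad|\G_\pm f(x)|\leqslant c\,\I f(x),\quad x\in X.
\end{equation*}
\end{lemma}

\begin{proof}
Let $b\in W_2^1$ and $D_\pm b\in L_q$. In a coordinate disc, with a cut-off function $\xi$, the Cauchy--Pompeiu formula reads
\begin{equation}\label{3.6}
\xi\E^{\overline{\phi}}b=\frac{1}{\pi\overline{w}}*\Big(\E^{\overline{\phi}}\big(\xi D_\pm b+b\,\p\xi\big)\Big).
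\end{equation}
Here $\phi$ corresponds to $C\pm\eta$ and is bounded in $W_p^2$, and forms are identified with their coefficients. We cover $X$ by smaller discs near which $\xi=1$. Then (\ref{3.6}) and the Calder\'on--Zygmund inequality give
\begin{equation}\label{3.7}
|b|\leqslant c\,\I(D_\pm b)+c\|b\|_{L_1},\qquad\|b\|_{W_q^1}\leqslant c\|D_\pm b\|_{L_q}+c\|b\|_{L_1}.
\end{equation}

We claim that $\|b\|_{L_1}\leqslant c\|D_Cb\|_{L_1}$. Otherwise there is a sequence with $\|b\|_{L_1}=1$ and $\|D_Cb\|_{L_1}\to0$. By (\ref{3.6}) with $\eta=0$ it is precompact in $L_1$. For a limit point $b$ the function $\E^{\overline{\phi}}b$ is antiholomorphic, which contradicts Lemma~\ref{lm3.2}. Since $\eta\to0$ uniformly, the same inequality holds for $D_\pm$.

Lemma~\ref{lm3.3}(b) implies $\|\Prj_\pm f\|_{L_\infty}\leqslant c\|f\|_{L_1}$. Also $\|f\|_{L_1}\leqslant c\,\I f(x)$ for all $x$. It remains to apply (\ref{3.7}) to $b=\G_\pm f$.
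\end{proof}

\section{Asymptotics of the oscillatory integrals}

In this section we show that the rapidly oscillating forms $E^{\pm2}\a_j^\mp$ contribute only through small neighbourhoods of the edges. Let $\chi\in C^\infty(\mathbb{R})$ vanish on $(-\infty,1]$ and equal one on $[2,+\infty)$. Near $P\in Z$ we use the scale $\rho:=\tau^{-1/m}$.

\begin{lemma}\label{lm4.1}
The functions $\tau^{s_j}\G_\pm(E^{\pm2}\a_j^\mp)$ are uniformly bounded and tend to zero at each point of $X\setminus Z$. If $\a$ is a fixed smooth $(1,0)$-form vanishing near $Z$, then $\G_\pm(E^{\pm2}\a)\to0$ uniformly.
\end{lemma}

\begin{proof}
Since $2\iu\vartheta^{1,0}=\om$, it follows from (\ref{3.2}) that
\begin{equation*}
D_\pm(E^{\pm2}y)=E^{\pm2}(\pm\tau y\,\om+D_\mp y),\qquad y\in W_q^1.
\end{equation*}
Let $\chi_\tau$ equal $\chi(|w|/\rho)$ near each $P\in Z$ and one elsewhere. Given a form $\a\in W_q^1$, we put
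\begin{equation*}
y:=\pm\frac{\chi_\tau\a}{\tau\om},\qquad R:=(1-\chi_\tau)\a-D_\mp y.
\end{equation*}
Then $E^{\pm2}\a=D_\pm(E^{\pm2}y)+E^{\pm2}R$, and Lemma~\ref{lm3.4} yields
\begin{equation}\label{4.1}
|\G_\pm(E^{\pm2}\a)|\leqslant|y|+c\,\I R.
\end{equation}
If $\a$ is fixed and vanishes near $Z$, the right-hand side is $\Odr(\tau^{-1})$. This proves the second statement.

Let $\a=\a_j^\mp$, $s=s_j$, and $\e:=1-s\in(0,1)$. Outside the coordinate discs around $Z$ we have $\tau^sy=\Odr(\tau^{-\e})$ in $W_q^1$. So this region contributes $\Odr(\tau^{-\e})$ to $\tau^s(|y|+\I R)$.

In the disc around $P$ we denote $\Lambda(w):=\rho^\e(\rho+|w|)^{-\e}$. Using (\ref{3.1}), the inequality $\kappa_P(s)+1\geqslant sm$, and the fact that $y=0$ for $|w|<\rho$, we obtain
\begin{equation*}
\tau^s|y|\leqslant c\Lambda,\qquad\tau^s|R|\leqslant\frac{c\Lambda}{\rho+|w|}+c\Lambda F,\qquad F:=|\nabla f|+|C\mp\eta|.
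\end{equation*}
The functions $F$ are bounded in $L_q$, while $\Lambda\leqslant1$ and $\Lambda\to0$ for $w\neq0$. Hence $\Lambda F\to0$ in $L_{q_1}$ for $2<q_1<q$, and $\I(\Lambda F)\to0$ uniformly.

It remains to consider
\begin{equation*}
\int\limits_{\mathbb{R}^2}\frac{\rho^\e\di^2w}{(\rho+|w|)^{1+\e}|w-w_0|}.
\end{equation*}
By the rearrangement inequality this integral is largest at $w_0=0$, where it equals $2\pi/\e$. For $w_0\neq0$ we drop $\rho$ in the denominator and get the bound $c\rho^\e|w_0|^{-\e}$, which tends to zero. In view of (\ref{4.1}) the proof is complete.
\end{proof}

\begin{lemma}\label{lm4.2}
The numbers $\tau^{s_j+s_k}(E^2\a_j^-,\a_k^+)$ converge to the entries $\mathsf{M}_{jk}$ of a positive definite matrix. Namely, $\mathsf{M}_{jk}=0$ if $s_j\neq s_k$, and
\begin{equation}\label{4.2}
\mathsf{M}_{jk}=\frac{\pi\,\Gamma(s)}{\Gamma(1-s)}\sum_{P\in Z}\frac{l_P^s(\a_j)\,\overline{l_P^s(\a_k)}}{m_P},\qquad\text{if}\quad s_j=s_k=s,
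\end{equation}
where $\Gamma(\cdot)$ is the Gamma function.
\end{lemma}

\begin{proof}
Positive definiteness follows from (\ref{4.2}), Lemma~\ref{lm3.3}(a) and the inequality $0<s<1$. To find the limit, we put $s:=s_j$, $s':=s_k$, and use a fixed partition of unity.

In a disc containing no zeros of $\om$ we take a coordinate with $\om=\dd w$. By (\ref{3.2}) the corresponding integral is $\int\E^{\tau(w-\overline{w})}F\di^2w$, where $F$ is compactly supported and bounded in $W_p^2$. Two integrations by parts show that it is $\Odr(\tau^{-2})$. This is negligible, since $s+s'<2$.

Near $P\in Z$ we have to study
\begin{equation*}
\tau^{s+s'}\int\E^{\tau(w^m-\overline{w}^m)}w^\kappa\overline{w}^{\kappa'}F\di^2w,\qquad\kappa:=\kappa_P(s),\quad\kappa':=\kappa_P(s').
\end{equation*}
The functions $F$ are again compactly supported and bounded in $W_p^2$. Since $E(P)\to1$ and $\eta\to0$, they converge uniformly. The limit at $w=0$ is $f_j(0)\overline{f_k(0)}$, where $f_j$, $f_k$ are the coefficients of $\a_j$, $\a_k$ in (\ref{3.1}). We fix $L>1$ and split the integral by means of $\chi_L:=\chi(|w|/(L\rho))$.

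In the part containing $\chi_L$ we integrate by parts twice, using
\begin{equation*}
\p_w\p_{\overline{w}}\,\E^{\tau(w^m-\overline{w}^m)}=-\tau^2m^2|w|^{2m-2}\E^{\tau(w^m-\overline{w}^m)}.
\end{equation*}
With $\gamma:=(2-s-s')m>0$, this part is bounded by
\begin{equation}\label{4.3}
c\rho^\gamma\int\limits_{|w|>L\rho}|w|^{-\gamma}\Big(\frac{1}{|w|^2}+\frac{|\nabla F|}{|w|}+|\nabla^2F|\Big)\di^2w\leqslant cL^{-\gamma},
\end{equation}
where $c$ does not depend on $L$. Here we have used that $|\nabla F|/|w|$ is bounded in $L_1$, because $q>2$.

In the other part we substitute $w=\rho\xi$. It becomes
\begin{equation*}
\rho^{(\kappa+1-sm)+(\kappa'+1-s'm)}\int\E^{2\iu\IM\xi^m}\xi^\kappa\overline{\xi}^{\kappa'}\big(1-\chi(|\xi|/L)\big)F(\rho\xi)\di^2\xi.
\end{equation*}
This tends to zero unless both $sm$ and $s'm$ are integers. If they are, the limit is $l_P^s(\a_j)\overline{l_P^{s'}(\a_k)}J_L$, where $J_L$ is the last integral with $F=1$.

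The rotation $\xi\mapsto\E^{2\pi\iu/m}\xi$ multiplies $J_L$ by $\E^{2\pi\iu(s-s')}$. Thus $J_L=0$ for $s\neq s'$. For $s=s'$ the substitution $y=\xi^m$ gives
\begin{equation*}
J_L=\frac1m\int\E^{2\iu\IM y}|y|^{2s-2}\big(1-\chi(|y|^{1/m}/L)\big)\di^2y.
\end{equation*}
For $0<s<1$ the Fourier transform of $|y|^{2s-2}$ on $\mathbb{R}^2$ at the frequency $\mathsf{k}$ is $\pi4^s|\mathsf{k}|^{-2s}\Gamma(s)/\Gamma(1-s)$. The cut-off amounts to convolving it with an approximate identity of Schwartz class. Evaluating at $|\mathsf{k}|=2$, we get
\begin{equation*}
\lim_{L\to+\infty}J_L=\frac{\pi\,\Gamma(s)}{m\,\Gamma(1-s)}.
\end{equation*}
We let first $n\to\infty$ and then $L\to+\infty$. By (\ref{4.3}) this gives the stated limits.
\end{proof}

\section{Absence of non-trivial solutions}

\begin{proof}[Proof of Theorem~\ref{th1.4}]
For a real $1$-form $B\in W_p^1$ and $u,v\in W_2^1(X)$ we have
\begin{equation*}
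\int\limits_X\langle\dd u+\iu Bu,\dd v+\iu Bv\rangle\di S=4(D_Bu,D_Bv)+\int\limits_Xu\overline{v}\di B.
\end{equation*}
This follows by integration by parts for smooth data and by density in general. We take $B=A+z\theta$ with real $z$. Both sides are polynomials in $z$, so the identity extends to the sesquilinear form in (\ref{1.3}) for complex $z$.

Let $t$ and $\tau=\tau_n$ be from Lemma~\ref{lm3.3}. Since $\theta^{1,0}=\iu\vartheta^{1,0}$, for $z=t-\iu\tau$ the equation (\ref{1.3}) becomes
\begin{equation*}
(D_{C+\tau\vartheta}u,D_{C-\tau\vartheta}v)=\int\limits_Xu\overline{v}\di\mu,\qquad v\in W_2^1(X).
\end{equation*}
Suppose that it has a non-trivial solution for infinitely many $n$, and pass to this subsequence. We put $b:=Eu$ and $a:=E^{-2}D_+b$, and replace $v$ by $Ev$. By (\ref{3.4}),
\begin{equation}\label{5.1}
D_+b=E^2a,\qquad(a,D_-v)=\int\limits_XE^{-2}b\,\overline{v}\di\mu,\quad v\in W_2^1(X).
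\end{equation}

We decompose
\begin{equation*}
a=\sum_{j=1}^Nc_j\tau^{s_j}\a_j^-+\beta,\qquad\beta:=a-\Prj_-a.
\end{equation*}
For a form $f\in L_q$ we have $(\beta,f)=(a,f-\Prj_-f)=(a,D_-\G_-f)$. Hence
\begin{equation}\label{5.2}
(\beta,f)=\int\limits_XE^{-2}b\,\overline{\G_-f}\di\mu.
\end{equation}
Lemma~\ref{lm3.4} and Fubini's theorem give $|(\beta,f)|\leqslant c\int_X|f|\,\I(b\mu)\di S$. By duality and Lemma~\ref{lm3.1},
\begin{equation}\label{5.3}
\|\beta\|_{L_q}\leqslant c\|b\|_\mu.
\end{equation}
If $\|b\|_\mu$ and all $c_j$ vanish, then $a=0$, and so $b=\G_+(E^2a)=0$. We can therefore normalize the solution by
\begin{equation}\label{5.4}
\|b\|_\mu+\sum_{j=1}^N|c_j|=1.
\end{equation}
We are going to show that both terms tend to zero.

The first equation in (\ref{5.1}) yields
\begin{equation}\label{5.5}
b=\sum_{j=1}^Nc_j\tau^{s_j}\G_+(E^2\a_j^-)+\widetilde{b},\qquad\widetilde{b}:=\G_+(E^2\beta),
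\end{equation}
and all the functions here are continuous. Since $|\mu|(Z)=0$, the sum tends to zero in $L_2(|\mu|)$ by Lemma~\ref{lm4.1} and dominated convergence.

The forms $E^2\beta$ are bounded in $L_q$ by (\ref{5.3}). For a smooth form $\a$ vanishing near $Z$, the identity (\ref{5.2}) with $f=E^{-2}\a$ and Lemma~\ref{lm4.1} show that $(E^2\beta,\a)\to0$. Such forms are dense in the dual of $L_q$, so $E^2\beta\to0$ weakly. By Lemma~\ref{lm3.3}(b) we also have $\Prj_+(E^2\beta)\to0$. Thus $D_+\widetilde{b}\to0$ weakly in $L_q$.

By Lemma~\ref{lm3.4} the functions $\widetilde{b}$ are bounded in $W_q^1$. Each of their weak limit points lies in $\ker D_C=\{0\}$. The embedding of $W_q^1$ into the continuous functions is compact, so $\widetilde{b}\to0$ uniformly. Now (\ref{5.5}) gives
\begin{equation}\label{5.6}
\|b\|_\mu\to0.
\end{equation}

Finally, the form $E^2a=D_+b$ is orthogonal to each $\a_k^+$. This is the finite system
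\begin{equation*}
\sum_{j=1}^Nc_j\,\tau^{s_j+s_k}(E^2\a_j^-,\a_k^+)=-\tau^{s_k}(\beta,E^{-2}\a_k^+),\qquad k=1,\ldots,N.
\end{equation*}
By (\ref{5.2}) and Lemma~\ref{lm4.1} its right-hand side is bounded by $c\|b\|_\mu$, and so tends to zero. By Lemma~\ref{lm4.2} its matrix converges to an invertible one. Hence all $c_j$ tend to zero. Together with (\ref{5.6}) this contradicts (\ref{5.4}). Thus for all large $n$ the equation (\ref{1.3}) with $z=t-\iu\tau_n$ has only the trivial solution.
\end{proof}

\end{document}
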